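\documentclass[a4paper,10pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\sym}[2]{\left(\frac{#1}{#2}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}
\title{Non-vanishing of quadratic twists along the values of a quadratic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
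We prove that the root number is the only obstruction to the non-vanishing of infinitely many central values among the twists of a newform by the rational values of a quadratic polynomial $Q$. In particular, an elliptic surface $Q(t)y^2=x^3+\alpha x+\beta$ with one fibre of root number $+1$ has infinitely many fibres of rank zero. In the much thinner family of integer values $Q(n)$ with $|n|\leq X$, we obtain $X^{1/6-\epsilon}$ non-vanishing twists, either from a single one or under a local hypothesis. The latter covers the twists by $n^2+1$ of every semistable elliptic curve whose conductor is not a sum of two squares.
\end{abstract}

\maketitle

\section{Introduction}

The non-vanishing of central values in families of quadratic twists has been studied for a long time, largely because of its consequences for ranks of elliptic curves. In this paper we treat the families cut out by a quadratic polynomial. By work of Waldspurger \cite{W91}, Bump--Friedberg--Hoffstein \cite{BFH} and Friedberg--Hoffstein \cite{FH}, a non-vanishing twist can be found subject to finitely many local conditions, provided that these allow the root number to be $+1$. Ono--Skinner \cite{OS} showed that such twists are plentiful, and for elliptic curves a proof of Goldfeld's conjecture on the mean analytic rank has recently been announced \cite{OAI}. These results do not reach the values of an irreducible quadratic polynomial. Even when the variable is rational, such values satisfy a condition at half of all primes.

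To fix the setting, let $f\in S_{2k}^{new}(\Gamma_0(N))$ be a newform, with $k,N\geq 1$ arbitrary, and let $\pi_f$ be the associated representation of $\PGL_2(\A)$. For $d\in\Q^\times$ let $\chi_d$ be the character of $\Q(\sqrt d)$. We write $L(f,d,k)=L(1/2,\pi_f\otimes\chi_d)$ for the central value of the twist, and $w(d)\in\{\pm1\}$ for its root number. Let
\[
Q(x)=Ax^2+Bx+C\in\Z[x],\qquad A\neq0,\quad \Delta=B^2-4AC\neq 0 .
\]
The question is whether $L(f,Q(t),k)\neq0$ for infinitely many square classes $Q(t)$, as soon as the root number $+1$ occurs in the family. If $f$ corresponds to an elliptic curve $E:y^2=x^3+\alpha x+\beta$, the twists $E^{(Q(t))}$ are the fibres of the rational elliptic surface $Q(t)y^2=x^3+\alpha x+\beta$, and one is asking for fibres of rank zero.

For rational $t$ this is the `nonlinear family' of Munshi. He evaluated the first moment of the central derivatives of order at least $8$ over sums of two squares \cite{M1}, and of the first derivative for CM curves \cite{M2}. Very recently, following X.~Li's work \cite{Li} on the second moment, the first derivative has been reached without complex multiplication by Huang--Wei \cite{HW} and Hamdar--Sabuncu \cite{HS}; see also Wei--Zhai \cite{WZ}. This produces fibres of rank one. The method profits from a factor $\log X$ in the main term which is absent for the central value itself, and as far as we know the question above has remained open. For integer $t$ even less seems to be known. There are then only $X$ twists, of conductor up to $X^4$. For special polynomials such as $x^2-1$ one can use Pell's equation, but the guaranteed number of twists is only a power of $\log X$.

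Our approach avoids moments of $L$-values and works with their square roots, the Fourier coefficients $c(\xi)$ of a form $h$ of half-integral weight. After completing the square, $Q$ becomes $t^2+a$. If $\theta$ is a unary theta series, the $a$-th Fourier coefficient of $h\overline\theta$ is a weighted sum of the numbers $c(t^2+a)$, and we expand it over the spectrum of $\SL_2$. For forms of integral weight, expansions of this type have been used to obtain upper bounds by Sarnak \cite{Sarnak}, Blomer \cite{Blomer} and Templier--Tsimerman \cite{TT}. The coefficients of our expansion are the periods $\langle h\overline\theta,g\rangle$. By Ichino \cite{Ichino} and Qiu \cite{Qiu} their squares are central values of degree $6$, although we shall not need this formula.

The difficulty is that different cusp forms $g$ with the same Laplace eigenvalue might cancel each other. For rational $t$ they can be separated by Hecke operators. For integer $t$ these are not available, since they introduce denominators. We replace them by test vectors which respect integrality, but which work only in the absence of Steinberg components. By Deligne--Serre, forms of weight one have no such components, and we construct a form of weight one with non-zero period by a seesaw argument.

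Let us call $t\in\Q$ \emph{regular} if $Q'(t)\neq0$ and $AQ(t)$ is positive and not a square. Since $4AQ=Q'^2-\Delta$, all but finitely many $t$ with a given denominator are regular. For $m\geq1$, let $\mathcal N_m(X)$ be the number of classes $d\in\Q^\times/\Q^{\times2}$ with $L(f,d,k)\neq0$ which contain $Q(n/m)$ for some integer $|n|\leq X$. Our first result answers the question for rational $t$.

\begin{theorem}\label{thm:rational}
Suppose that $w(Q(t_0))=+1$ for some $t_0\in\Q$ with $Q(t_0)\ne 0$. Then $L(f,Q(t),k)\neq0$ for infinitely many square classes $Q(t)$ with $t\in\Q$. If moreover $AQ(t_0)>0$, then such a $t$ can be found arbitrarily close to $t_0$ at any finite set of primes, and there is an integer $m\geq 1$ such that $\mathcal N_m(X)\gg X^{1/6-\epsilon}$ as $X\to\infty$, for every $\epsilon>0$.
\end{theorem}

To remove the denominator $m$ we need an additional assumption. For an infinite-dimensional irreducible representation $\sigma$ of $\PGL_2(\Q_v)$ and $e\in\Q_v^\times$, recall Waldspurger's sign
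\[
\sym e\sigma=\chi_e(-1)\,\varepsilon(1/2,\sigma)\,\varepsilon(1/2,\sigma\otimes\chi_e).
\]
It equals $+1$ if $e$ is a square or $\sigma$ is a principal series. It equals $-1$ for every non-square $e$ if $\sigma$ is the Steinberg representation or a real discrete series. Given an integer $n_0$, any one of the following will suffice:
\begin{gather}
n_0\text{ is regular and }L(f,Q(n_0),k)\neq0;\tag{H1}\label{H1}\\
\Delta<0,\text{ and }\ (\Delta,e)_\ell=\sym{e}{\pi_{f,\ell}\otimes\chi_{Q(n_0)}}=-1\ \text{ for some prime $\ell$ and some }e\in\Q_\ell^\times;\tag{H2}\label{H2}\\
Q\text{ has an integer root.}\tag{H3}\label{H3}
\end{gather}
Hypothesis \eqref{H2} is purely local. For an elliptic curve and $\Delta<0$, it holds whenever $E^{(Q(n_0))}$ has split multiplicative reduction at a prime which does not split in $\Q(\sqrt\Delta)$.

\begin{theorem}\label{thm:integral}
Let $n_0$ be an integer with $AQ(n_0)>0$ and $w(Q(n_0))=+1$, and assume one of \eqref{H1}, \eqref{H2}, \eqref{H3}. Then $\mathcal N_1(X)\gg X^{1/6-\epsilon}$ as $X\to\infty$, for every $\epsilon>0$.
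\end{theorem}

In particular, for every $f$ and $Q$, either $\mathcal N_1(X)$ is bounded or it grows at least like $X^{1/6-\epsilon}$. Under \eqref{H1} or \eqref{H2} the result holds in each arithmetic progression containing $n_0$, as one sees by applying it to $Q(Mx+n_0)$. Together with Kolyvagin's theorem \cite{Kol}, we obtain:

\begin{corollary}\label{cor:elliptic}
Let $E$ be an elliptic curve over $\Q$.
\begin{itemize}
\item[i)] If one of the curves $E^{(Q(t))}$, $t\in\Q$, has root number $+1$, then infinitely many of them, pairwise non-isomorphic, have finite Mordell--Weil and Tate--Shafarevich groups.
\item[ii)] If $E$ is semistable and its conductor has a prime factor $\ell\equiv3\pmod4$, then both groups are finite for $\gg X^{1/6-\epsilon}$ distinct twists $E^{(n^2+1)}$ with $1\leq n\leq X$.
\end{itemize}
\end{corollary}

\begin{rem}
Hypothesis \eqref{H1} is verified by computing one $L$-value. For instance, the twist of $y^2=x^3-x$ by $3$ has non-zero central value. Hence, for each integer $b\neq0$, at least $X^{1/6-\epsilon}$ of the numbers $n^2+bn+3$ with $|n|\leq X$ are not congruent, once $X$ is large.
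\end{rem}

\begin{rem}
We expect Theorem \ref{thm:integral} to hold without any of the three hypotheses, but we do not prove this. The exponent is $1/2-\beta$, where $\beta=1/3$ is the subconvex exponent for quadratic twists due to Conrey--Iwaniec \cite{CI} and, for arbitrary level, to Nelson \cite{Nelson}. The exponent $\beta=3/8$ of Blomer--Harcos \cite{BH} would give all our statements with $1/8$ in place of $1/6$.
\end{rem}

\subsection{Outline of the paper}
Section \ref{sec:forms} collects what we need about automorphic forms on $\SL_2$ and its double cover. In Section \ref{sec:theta} we construct the form of weight one. Section \ref{sec:main} proves the main results, assuming three local propositions. These are established in Sections \ref{sec:unramified} and \ref{sec:split}.

\subsection{Notation and measures}
We write $\A$ for the adeles of $\Q$ and $\A_f$ for the finite adeles. For a finite set of primes $S$ we have $\A=\Q_S\times\A^S$, where $\Q_S=\prod_{p\in S}\Q_p$. Let $\psi$ be the standard character of $\A/\Q$, with $\psi_\infty(x)=e^{2\pi ix}$, and put $\psi^\xi(x)=\psi(\xi x)$. The Hilbert symbol is $(\,,\,)_v$. Our $L$-functions do not include Gamma factors.

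Let $G=\SL_2$, let $P$ be its upper triangular subgroup, and put $K_p=G(\Z_p)$ and
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad m(y)=\begin{pmatrix}y&0\\0&y^{-1}\end{pmatrix}.
\]
A tilde denotes the preimage of a subgroup, or a lift of an element, in the metaplectic double cover. The groups $G(\Q)$, $n(\A)$, $m(\R_{>0})$, and $K_p$ for odd $p$, are regarded as subgroups of the cover. A representation is \emph{unramified} at $p$ if it has a non-zero $K_p$-fixed vector. At the real place, all vectors are finite under the maximal compact subgroup.

Compact groups and the quotients $[H]=H(\Q)\backslash H(\A)$ carry probability measures, and $e_J$ denotes the average over a compact group $J$. The Fourier coefficients of a function $\Phi$ on $G(\Q)\backslash\widetilde G(\A)$ are
\[
W_\xi\Phi(g)=\int_{\Q\backslash\A}\Phi(n(x)g)\psi(-\xi x)\,dx,\qquad \xi\in\Q .
\]
By strong approximation, a function $\Phi$ of finite level is determined by its restriction to $\widetilde G(\R)$. A local representation is \emph{$\psi^\xi$-generic} if it has a non-zero $\psi^\xi$-Whittaker functional. For irreducible representations and $\xi\neq0$, such a functional is unique up to scalars. Implied constants may depend on $\epsilon$ and on all fixed data.

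\section{Automorphic forms and representations}\label{sec:forms}

From now on $\pi$ is the representation of $\PGL_2(\A)$ attached to a newform of weight $2k$, and $a\in\Q^\times$. The letter $S$ denotes a finite set of primes containing $2$, the primes at which $\pi$ ramifies, and the primes at which $a$ is not a unit.

\subsection{Automorphic forms for $\widetilde{\SL}_2$}
For $d,e\in\Q^\times$, the definition of Waldspurger's sign gives
\begin{equation}\label{eq:sign}
\varepsilon(1/2,\pi\otimes\chi_{de})=\varepsilon(1/2,\pi\otimes\chi_d)\prod_v\sym{e}{\pi_v\otimes\chi_d}.
\end{equation}
Let $\omega$ be the Weil representation on $\mathcal S(\A)$ attached to $\psi$. Locally,
\[
\omega(n(x))\phi(t)=\psi(xt^2)\phi(t),\qquad \omega(\tilde m(y))\phi(t)=\gamma(\tilde m(y))|y|^{1/2}\phi(yt),
\]
where $\gamma$ is a genuine unitary character. For a character $\mu$ of $\Q_p^\times$, let $\tilde I(\mu)$ be the space of smooth functions $h$ on $\widetilde G(\Q_p)$ with $h(n(x)\tilde m(y)g)=\gamma(\tilde m(y))\mu(y)|y|h(g)$.

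\begin{theorem}[Waldspurger \cite{W80,W91}]\label{thm:W}
Let $d\in\Q_{>0}$ satisfy $\varepsilon(1/2,\pi\otimes\chi_d)=1$. There is an irreducible genuine cuspidal representation $\tilde\pi$ of $\widetilde G(\A)$ with the following properties.
\begin{itemize}
\item[i)] $\tilde\pi_\infty$ is the holomorphic discrete series of weight $k+1/2$. For $p\notin S$ one has $\tilde\pi_p=\tilde I(\mu_p)$, with $\mu_p$ unramified and (by Deligne's bound) unitary.
\item[ii)] For $e\in\Q_v^\times$, the representation $\tilde\pi_v$ is $\psi^{de}$-generic if and only if $\sym e{\pi_v\otimes\chi_d}=1$.
\item[iii)] For $\xi\in\Q^\times$, the map $W_\xi$ is non-zero on $\tilde\pi$ if and only if all $\tilde\pi_v$ are $\psi^\xi$-generic and $L(1/2,\pi\otimes\chi_\xi)\neq0$.
\end{itemize}
\end{theorem}

We say that $\tilde\pi$ is attached to $(\pi,d)$. For $p\notin S$, the \emph{spherical} vectors are the $K_p$-fixed vector $h_p^\circ\in\tilde\pi_p$ with $h_p^\circ(1)=1$, and $\phi_p^\circ=\mathbf 1_{\Z_p}$. We call $h\in\tilde\pi$ \emph{holomorphic} if it has weight $k+1/2$. In that case $W_\xi h=0$ for $\xi\leq0$, and for $\xi>0$ we define $c_h(\xi)$ by
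\begin{equation}\label{eq:coefficient}
W_\xi h(m(\sqrt y))=c_h(\xi)\,\xi^{-1/2}(\xi y)^{k/2+1/4}e^{-2\pi\xi y},\qquad y\in\R_{>0}.
\end{equation}
We put $c_h(\xi)=0$ for $\xi\leq 0$.

\begin{lemma}\label{lem:bound}
Let $h\in\tilde\pi$ be a holomorphic pure tensor, spherical outside $S$. If $\xi\in\Q_{>0}$ stays in a compact subset of $\Q_S^\times$, then $c_h(\xi)\ll\xi^{1/6+\epsilon}$.
\end{lemma}

\begin{proof}
We may assume that $\xi$ is integral outside $S$. Write $\xi=\xi_0r^2$, with $r$ a positive integer prime to $S$ and $\xi_0$ square-free outside $S$. The Hecke relations and Deligne's bound give $c_h(\xi)\ll r^\epsilon|c_{h'}(\xi_0)|$, where $h'$ is one of the finitely many translates of $h$ by elements $\tilde m(y)$ with $y\in\prod_{p\in S}\Z_p^\times$. Waldspurger's formula \cite{W81}, in the general form of \cite{BM}, gives $|c_{h'}(\xi_0)|^2\ll L(1/2,\pi\otimes\chi_{\xi_0})$, because its local factors at $S$ are locally constant in $\xi_0$. Finally, $L(1/2,\pi\otimes\chi)\ll\operatorname{cond}(\chi)^{1/3+\epsilon}$ for fixed $\pi$ and quadratic $\chi$, by \cite[Theorem 1.1]{Nelson}.
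\end{proof}

For $\phi\in\mathcal S(\A)$ let $\theta_\phi(g)=\sum_{t\in\Q}\omega(g)\phi(t)$, and for $h\in\tilde\pi$ put
\[
\Phi_{h,\phi}=h\,\overline{\theta_\phi}.
\]
This is a function on $[G]$ which decreases rapidly together with all its derivatives. The map $h\otimes\bar\phi\mapsto\Phi_{h,\phi}$ is $G(\A_f)$-equivariant. Multiplying the two Fourier expansions, we find
\begin{equation}\label{eq:basic}
W_b\Phi_{h,\phi}(g)=\sum_{t\in\Q}W_{t^2+b}h(\tilde g)\,\overline{\omega(\tilde g)\phi(t)},\qquad b\in\Q .
\end{equation}

\subsection{Automorphic forms for $\SL_2$}
Let $\tau$ run over the irreducible cuspidal representations of $G(\A)$, and write $\Phi_\tau$ for the orthogonal projection of $\Phi\in L^2([G])$ to $\tau$. We use the following facts, due to Labesse--Langlands \cite{LL} and Ramakrishnan \cite[Section 4.1]{Ram}. The cuspidal spectrum has multiplicity one. Two cuspidal representations lie in the same $L$-packet if and only if they agree at almost all places. Each cuspidal packet has exactly one member which is $\psi^a$-generic at every place, and $W_a$ is non-zero on this member.

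We also recall that a local packet has at most one unramified member. If $p\notin S$ and $\tau_p$ is unramified, then $\tau_p$ has a $\psi^a$-Whittaker functional which is non-zero on the $K_p$-fixed line. This follows from the same statement for $\GL_2$.

A vector $x\in\tau$ will be called \emph{$S$-null} if it is killed by every linear form on $\tau$ which transforms under $n(\Q_S)$ by $\psi^a$.

\begin{lemma}\label{lem:null}
Let $\Phi$ be a smooth cuspidal function on $[G]$, fixed by $K_p$ for all $p\notin S$. Suppose that $\sum_{\tau\in\mathcal C}W_a\Phi_\tau$ vanishes on $G(\R)$ for every packet $\mathcal C$. Then $\Phi_\tau$ is $S$-null for every $\tau$ such that $\tau_\infty$ is $\psi^a$-generic.
\end{lemma}

\begin{proof}
We may assume that $\Phi_\tau\neq0$, so that $\tau_p$ is unramified and $\psi^a$-generic for $p\notin S$. If $\tau_p$ fails to be $\psi^a$-generic for some $p\in S$, every vector of $\tau$ is $S$-null. Otherwise $\tau$ is the only member of its packet on which $W_a$ is non-zero, and so $W_a\Phi_\tau$ vanishes on $G(\R)$. Now $W_a$ factors as a product of local Whittaker functionals, and those outside $S$ are non-zero on the spherical vectors. Applying the functionals at $S$ to $\Phi_\tau$ therefore leaves a vector of $\tau_\infty$ with zero Whittaker function. This vector is zero, and by local uniqueness $\Phi_\tau$ is $S$-null.
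\end{proof}

By a \emph{box} we mean a group $Y=\prod_{p\in S}(1+p^{j_p}\Z_p)$ with all $j_p\geq1$ and $j_2\geq2$. The set $aY^2$ is then a coset $a+\Lambda$ of a compact open subgroup $\Lambda\subset\Q_S$.

\begin{lemma}\label{lem:spread}
Let $Y$ be a box, and let $x\in\tau$ be such that $m(y)x$ is $S$-null for all $y\in Y$. Then $W_bx$ vanishes on $G(\R)$ for every rational $b\in aY^2$. Moreover, $x$ is orthogonal to every cusp form $\vartheta$ such that $W_b\vartheta$ vanishes on $G(\R)$ for all rational $b\notin aY^2$.
\end{lemma}

\begin{proof}
Let $b=ay^2$ with $y\in Y$, and let $g\in G(\R)$. The linear form $x'\mapsto W_bx'(g\,m(y)^{-1})$ transforms under $n(\Q_S)$ by $\psi^a$. It therefore kills $m(y)x$, which is the first assertion. For the second, let $\Lambda^\perp\subset\Q_S$ be the annihilator of $\Lambda$, and let $\mathbf e$ be the orthogonal projection onto the $\psi^a$-eigenspace of $n(\Lambda^\perp)$. On $G(\R)$, it keeps the Fourier coefficients with $b\in aY^2$ and removes the others. Hence $\mathbf ex=0$ and $\mathbf e\vartheta=\vartheta$.
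\end{proof}

We say that $\tau$ has \emph{weight one} if $\tau_\infty$ is the holomorphic limit of discrete series $D_1^+$. This representation is $\psi^a$-generic when $a>0$. Such a $\tau$ occurs in the restriction of the representation of $\GL_2(\A)$ attached to a newform of weight one. By Deligne--Serre \cite{DS}, its local components are tempered and none of them is the Steinberg representation.

\begin{lemma}\label{lem:weightone}
Let $\Phi=\Phi_{h,\phi}$, and let $\Phi_1$ be the finite sum of the $\Phi_\tau$ with $\tau$ of weight one. If $W_a\Phi$ vanishes on $G(\R)$, then so does $W_a\Phi_1$.
\end{lemma}

\begin{proof}
Regard $\Phi$ as an element of $L^2(\Gamma\backslash G(\R))$ for a congruence subgroup $\Gamma$. All non-trivial irreducible subrepresentations of this space are cuspidal, so $\Phi_1$ is the $D_1^+$-isotypic component of $\Phi$. The map $W_a:L^2(\Gamma\backslash G(\R))\to L^2_{\rm loc}(G(\R))$ is continuous and commutes with right translations. Its kernel is thus a closed invariant subspace, and contains the isotypic components of each of its elements.
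\end{proof}

\begin{lemma}\label{lem:recurrence}
Suppose that $\Phi=\Phi_{h,\phi}$ is cuspidal and right invariant under $\SO(2)$, and that the function $M(y)=y^{-1/2}W_a\Phi(m(\sqrt y))$ on $\R_{>0}$ is not identically zero. Then there are $c>0$ and $c'>1$ such that, for all small $y_0>0$, one has $|M(y)|\geq c$ for some $y\in[y_0,c'y_0]$.
\end{lemma}

\begin{proof}
Expand $\Phi$ in Maass cusp forms, and collect those with the same eigenvalue $1/4+r^2$. This gives
\[
M(y)=\sum_r\rho_rK_{ir}(2\pi|a|y),
\]
where $r$ runs over distinct values, finitely many in $i\R_{\geq0}$ and the others in $\R_{>0}$. The norms of the projections of $\Phi$ decrease faster than any power of $r$. The $a$-th coefficient of a Maass form of norm one and fixed level is $\ll r^{O(1)}e^{\pi r/2}$ for $r\geq1$, while $K_{ir}(x)\ll e^{-\pi r/2}$ for all $x>0$. By Weyl's law, the part of the series with $r\geq1$ converges uniformly in $y$.

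As $x\to0$ we have $K_{ir}(x)=\operatorname{Re}\big(\Gamma(ir)(x/2)^{-ir}\big)+o(1)$ for $r>0$. The terms with $r>0$ therefore add up to $M_0(\log y)+o(1)$, where $M_0$ is a uniformly almost periodic function, which is non-zero unless all these $\rho_r$ vanish. On the other hand, $K_0(x)\sim-\log x$ and $K_\nu(x)\asymp x^{-\nu}$ for $\nu>0$. So if $\rho_r\neq0$ for some $r\in i\R_{\geq0}$, then $|M(y)|\to\infty$ as $y\to0$. Otherwise $M(y)=M_0(\log y)+o(1)$ with $M_0\neq0$, and $|M_0|$ exceeds half of its supremum somewhere in every sufficiently long interval.
\end{proof}

\section{Quadratic spaces and theta lifts}\label{sec:theta}

In this section $a>0$. We fix $t_0\in\Q$ such that $d=t_0^2+a$ satisfies $\varepsilon(1/2,\pi\otimes\chi_d)=1$, and let $\tilde\pi$ be attached to $(\pi,d)$.

\subsection{A definite ternary space}
Let $\delta<0$ be a square-free integer, and put $F=\Q(\sqrt\delta)$. Consider $V=\Q\oplus F$ with the positive definite form $q_V(t,z)=t^2+a\Nm(z)$. The space $V_v$ is isotropic if and only if $(-a,\delta)_v=1$, and it is then the sum of a hyperbolic plane and the line $\langle\delta\rangle$. We have $H=\SO(V)=\mathcal D^\times/\mathbb G_m$ for the quaternion algebra $\mathcal D=(-a,\delta)_\Q$. The stabilizer of $(1,0)$ is the torus $T=\SO(F)=F^\times/\mathbb G_m$.

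For $\varphi\in\mathcal S(V(\A))$, let $\theta_\varphi(g,x)$ be the theta kernel on $\widetilde G(\A)\times H(\A)$, and put
\[
\Theta(h,\varphi)(x)=\int_{[G]}h(\tilde g)\overline{\theta_\varphi(\tilde g,x)}\,dg .
\]
We impose the following condition on $\delta$:
\begin{equation}\label{eq:delta}
L(1/2,\pi\otimes\chi_\delta)\neq0,\quad\text{and for every $v$:}\quad(-a,\delta)_v=1\iff\tilde\pi_v\text{ is $\psi^\delta$-generic}.
\end{equation}

\begin{theorem}[Waldspurger \cite{W91}]\label{thm:lift}
Under \eqref{eq:delta}, the forms $\Theta(h,\varphi)$ span the Jacquet--Langlands transfer $\sigma$ of $\pi\otimes\chi_\delta$ to $H(\A)$. The map $\Theta$ is a tensor product of non-zero local maps $\Theta_v:\tilde\pi_v\otimes\overline{\mathcal S(V_v)}\to\sigma_v$, which are $\widetilde G(\Q_v)$-invariant and $H(\Q_v)$-equivariant.
\end{theorem}

If $p\notin S$ and $p\nmid\delta$, let $\varphi_p^\circ$ be the characteristic function of the self-dual lattice $\Z_p\oplus\Z_p[\sqrt\delta]$. Then $\Theta_p(h_p^\circ,\varphi_p^\circ)\neq0$, by the unramified theta correspondence \cite[Chapter 5]{MVW}.

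\subsection{A form of weight one with non-zero period}
The middle part of the next proof is a soft version of the use of CM points of $q$-power conductor in \cite{Vatsal}.

\begin{proposition}\label{prop:period}
Assume \eqref{eq:delta}. Let $q\notin S$ be a prime inert in $F$, and let $\Sigma$ consist of $q$ and the primes outside $S$ which divide $\delta$. Let $\U_S=\prod_{p\in S}\U_p$ be a compact open neighbourhood of $t_0$ in $\Q_S$, and let $Y=\prod_{p\in S} Y_p$ be a box. Then there are
\begin{itemize}
\item pure tensors $h\in\tilde\pi$ and $\phi\in\mathcal S(\A)$, spherical outside $S\cup\Sigma$, with $\phi$ supported on $\U_S\times\A^S$,
\item a cusp form $\vartheta$ in a finite sum of representations of weight one, with $W_b\vartheta=0$ on $G(\R)$ for $b\notin aY^2$,
\end{itemize}
such that $\langle\Phi_{h,\phi},\vartheta\rangle\neq0$.
\end{proposition}

\begin{proof}
For $p\in S$ put $\Omega_p=\{(t,z)\in V_p:t\in\U_p,\ \Nm(z)\in Y_p^2\}$. We first claim that $\Theta_p(h_p,\varphi_p)\neq0$ for some $h_p$ and some $\varphi_p$ supported on $\Omega_p$. The open set $\Omega_p$ contains $(t_0,1)$, so $q_V(\Omega_p)$ contains a ball $d+p^j\Z_p$ which avoids $0$. By Witt's theorem, the $H(\Q_p)$-translates of $\Omega_p$ cover $q_V^{-1}(d+p^j\Z_p)$. If the claim failed, $\Theta_p(\cdot,\varphi_p)$ would therefore vanish for all $\varphi_p$ supported on this last set. As $\tilde\pi_p$ is $\psi^d$-generic, it has a vector $h_p\neq0$ on which $n(p^{-j}\Z_p)$ acts by $\psi^d$. By invariance, $\Theta_p(h_p,\varphi_p)$ depends only on the restriction of $\varphi_p$ to $q_V^{-1}(d+p^j\Z_p)$, so it would vanish for every $\varphi_p$. Since $\tilde\pi_p$ is irreducible, this would force $\Theta_p=0$. The claim follows.

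The representation $\sigma_\infty$ of $\SO(3)$ has a $T(\R)$-fixed vector. We can thus choose pure tensors $h,\varphi$, spherical outside $S\cup\Sigma$ and with $\varphi_p$ supported on $\Omega_p$ for $p\in S$, such that $\mathbf f=\Theta(h,\varphi)$ is non-zero and fixed by $T(\R)$.

Next we show that $x\mapsto\mathbf f(xg)$ is non-constant on $T(\A)$ for some $g\in H(\Q_q)$. Suppose not. The $H(\Q_q)$-translates of $\mathbf f$ span a copy of $\sigma_q$, on which evaluation at $1$ is then a $T(\Q_q)$-invariant linear form. The torus $T(\Q_q)$ is compact, and its fixed space in $\sigma_q$ has dimension at most one \cite{W91}. Hence this linear form is the inner product with a smooth vector. The restriction of $\mathbf f$ to $H(\Q_q)$ is thus a matrix coefficient of the tempered representation $\sigma_q$, and tends to $0$ at infinity.

By strong approximation, there are distinct elements $\gamma_i\in H(\Q)$ which tend to $1$ away from $q$. Their $q$-components $\gamma_{i,q}$ tend to infinity, whereas $\mathbf f(\gamma_{i,q}g)\to\mathbf f(g)$ for every $g\in H(\Q_q)$. So $\mathbf f$ vanishes on $H(\Q_q)$, hence on $H(\Q)T(\A)H(\Q_q)$. This set is dense in $H(\A)$. Indeed, by strong approximation it suffices to compare reduced norms, and $\Q_{>0}\Nm(\A_F^\times)\Q_q^\times=\R_{>0}\A_f^\times$ because $q$ is inert in $F$. This contradicts $\mathbf f\neq0$.

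After translating $\varphi_q$, we therefore have $\int_{[T]}\mathbf f(x)\overline{\eta(x)}\,dx\neq0$ for a non-trivial character $\eta$ of $[T]$ which is trivial on $T(\R)$. Write $\varphi$ as a finite sum of products $\phi\otimes\varphi'$, with $\phi$ as in the statement, and with $\varphi'\in\mathcal S(\A_F)$ supported at each $p\in S$ on $\{z:\Nm(z)\in Y_p^2\}$. For $x\in T(\A)$ we have $\theta_{\phi\otimes\varphi'}(\tilde g,x)=\theta_\phi(\tilde g)\theta_{\varphi'}(g,x)$. Exchanging the integrals, we get $\langle\Phi_{h,\phi},\vartheta\rangle\neq0$ for one of the summands, where
\[
\vartheta(g)=\int_{[T]}\theta_{\varphi'}(g,x)\eta(x)\,dx .
\]
This is a theta series of the positive definite binary form $a\Nm$. It is cuspidal because $\eta\neq1$, and it generates copies of $D_1^+$ because $\eta_\infty=1$. On $G(\R)$, its Fourier coefficients are supported on the numbers $a\Nm(z)$ with $z\in F$ and $\Nm(z)\in Y^2$.
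\end{proof}

\section{The main results}\label{sec:main}

We work with the polynomial $t^2+a$ until the last subsection. Thus $t\in\Q$ is regular if $t\neq0$ and $t^2+a$ is a positive non-square. We call $t$ \emph{good} if it is regular and $L(1/2,\pi\otimes\chi_{t^2+a})\neq0$.

\subsection{Three local statements}
Let $p\notin S$, so that $p$ is odd, $a\in\Z_p^\times$, and $\tilde\pi_p=\tilde I(\mu)$ with $\mu$ unramified and unitary. Put $\mathcal V_p=\tilde\pi_p\otimes\overline{\omega_p}$, a representation of $G(\Q_p)$. For $u\in\Z_p^\times$, let $h_p^{[u]}$ be the projection of $h_p^\circ$ to the $\psi^u$-eigenspace of $n(p^{-1}\Z_p)$. In a holomorphic form $h$, replacing $h_p^\circ$ by $h_p^{[u]}$ keeps the coefficients $c_h(\xi)$ with $\xi\equiv u\pmod p$ and removes the others.

The first statement eliminates the continuous spectrum.

\begin{proposition}\label{prop:cuspidal}
Let $u\in\Z_p^\times$ be a non-square. Then $h_p^{[u]}\neq0$. If $h$ and $\phi$ are pure tensors with $h_p=h_p^{[u]}$, and with $\phi_p$ an odd function on $\Z_p/p\Z_p$, then $\Phi_{h,\phi}$ is cuspidal.
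\end{proposition}

The second provides a substitute for the Hecke operator at $p$ which leaves $\phi_p^\circ$ unchanged.

\begin{proposition}\label{prop:hecke}
There is a vector $h_p^-\in\tilde\pi_p$ with the following property. Let $\tau_p$ be an irreducible tempered representation of $G(\Q_p)$ other than the Steinberg representation. Then there is a number $\lambda(\tau_p)$ such that
\[
W\big(\alpha(h_p^-\otimes\overline{\phi_p^\circ})\big)=\lambda(\tau_p)\,W\big(\alpha(h_p^\circ\otimes\overline{\phi_p^\circ})\big)
\]
for every equivariant map $\alpha:\mathcal V_p\to\tau_p$ and every $\psi^a$-Whittaker functional $W$ on $\tau_p$. Non-isomorphic unramified representations have different values of $\lambda$.
\end{proposition}

The third allows us to drop integrality at the primes which split in $\Q(\sqrt{-a})$.

\begin{proposition}\label{prop:split}
Suppose that $-a$ is a square in $\Q_p$. Let $\tau_p$ be irreducible and tempered, and let $\alpha:\mathcal V_p\to\tau_p$ be equivariant. If all $\psi^a$-Whittaker functionals on $\tau_p$ kill $\alpha(h_p\otimes\overline{\phi_p})$ whenever $\phi_p$ is supported on $\Z_p$, then $\alpha=0$.
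\end{proposition}

\subsection{From one non-vanishing twist to many}

\begin{theorem}\label{thm:many}
Let $t_0$ be good, and let $\U$ be a compact open neighbourhood of $t_0$ in $\A_f$. As $X\to\infty$, the good $t\in\U$ with $|t|\leq X$ give $\gg X^{1/6-\epsilon}$ distinct square classes $t^2+a$.
\end{theorem}

\begin{proof}
Put $d=t_0^2+a$, and let $\tilde\pi$ be attached to $(\pi,d)$. By Theorem \ref{thm:W} there is a holomorphic pure tensor $h$ with $c_h(d)\neq0$. Enlarge $S$ so that $h$ is spherical, and $t_0$ and $d$ are units, outside $S$. Enlarging $S$ again and shrinking $\U$, we may assume that $\U=\prod_{p\in S}\U_p\times\prod_{p\notin S}\Z_p$, that $t^2+a$ has no zero on any $\U_p$, and that $\U\cap-\U=\emptyset$.

As $d$ is not a square, it is a non-residue modulo some prime $q\notin S$. Replace $h_q^\circ$ by $h_q^{[d]}$; this does not change $c_h(d)$. Define $\phi=\phi_\infty\otimes\phi_f$ by
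\[
\phi_\infty(t)=H_k(2\sqrt\pi\,t)e^{-2\pi t^2},\qquad \phi_q=\mathbf 1_{t_0+q\Z_q}-\mathbf 1_{-t_0+q\Z_q},\qquad\phi_p=\mathbf 1_{\U_p}\ \ (p\in S),
\]
with spherical components elsewhere. Here $H_k$ is the $k$-th Hermite polynomial, so $\phi_\infty$ has weight $k+1/2$. Then $\Phi_{h,\phi}$ is invariant under $\SO(2)$, and it is cuspidal by Proposition \ref{prop:cuspidal}. Put $b(t)=c_h(t^2+a)\phi_f(t)$. By \eqref{eq:coefficient} and \eqref{eq:basic}, the function $M$ of Lemma \ref{lem:recurrence} is
\begin{equation}\label{eq:M}
M(y)=y^{1/4}\sum_{\substack{t\in\Q\cap\U\\ t^2+a>0}}b(t)\,\big((t^2+a)y\big)^{k/2-1/4}H_k(2t\sqrt{\pi y})\,e^{-2\pi(2t^2+a)y}.
\end{equation}
The points of $\Q\cap\U$ have bounded denominators and distinct non-zero absolute values, and $b(t_0)\neq0$. As $y\to\infty$, the non-zero term with the smallest $|t|$ dominates the sum. So $M$ is not identically zero.

By Lemma \ref{lem:recurrence}, for every large $X$ there is $y\asymp X^{-2+\epsilon}$ with $|M(y)|\gg1$. By Lemma \ref{lem:bound}, the contribution of a given $t$ to \eqref{eq:M} is
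\[
\ll y^{1/4}(1+|t|)^{1/3+\epsilon}e^{-t^2y}.
\]
The terms with $|t|>X$ contribute $o(1)$ in total, and each of the others contributes $O(X^{-1/6+2\epsilon})$. Hence $b(t)\neq0$ for $\gg X^{1/6-2\epsilon}$ values $|t|\leq X$. All of these are regular, because $t^2+a\equiv d\pmod q$, and they are good by Theorem \ref{thm:W}.

It remains to see that each square class occurs $O(\log X)$ times. Choose an integer $m\geq1$ with $m^2a\in\Z$ and $m(\Q\cap\U)\subset\Z$. If $t^2+a\in D\Q^{\times2}$ with $D>1$ square-free, then $m(t+\sqrt{t^2+a})$ is an algebraic integer of $\Q(\sqrt D)$ of norm $-m^2a$, both of whose conjugates are $O(X)$. The elements of this norm fall into boundedly many classes modulo units, and the fundamental unit is at least $(1+\sqrt5)/2$. This gives the required bound, uniformly in $D$.
\end{proof}

\subsection{Rational values}

\begin{theorem}\label{thm:weak}
Let $t_0\in\Q$ be such that $d=t_0^2+a>0$ and $\varepsilon(1/2,\pi\otimes\chi_d)=1$. For every $S$, every neighbourhood of $t_0$ in $\Q_S$ contains a good $t$.
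\end{theorem}

\begin{proof}
Let $\tilde\pi$ be attached to $(\pi,d)$, and let $\U_S$ be a compact open neighbourhood of $t_0$. Fix a prime $q\geq5$ outside $S$. The polynomial $t^2+a$ takes non-residue values on $(q\pm1)/2\geq2$ classes modulo $q$. So there is $t_1\in\Z_q^\times$ such that $u=t_1^2+a$ is a non-square unit. Put
\[
S'=S\cup\{q\},\qquad \U'=\U_S\times(\pm t_1+q\Z_q)\subset\Q_{S'} .
\]
If $t\in\Q\cap\U'$ and $W_{t^2+a}$ is non-zero on $\tilde\pi$, then $t$ is good. Suppose that there is no such $t$. Choose a box $Y$ for $S'$ with $Y\U'=\U'$ and $Y_q=1+q\Z_q$.

Let $j$ be large. Choose a non-zero holomorphic pure tensor $h$, spherical outside $S'$, with $h_q=h_q^{[u]}$, and such that $n(p^{-j}\Z_p)$ acts on $h_p$ by $\psi^d$ for $p\in S$. This is possible because $\tilde\pi_p$ is $\psi^d$-generic. Let $\phi_f$ be the product of $\mathbf 1_{\U_S}$, of $\mathbf 1_{t_1+q\Z_q}-\mathbf 1_{-t_1+q\Z_q}$, and of the spherical vectors outside $S'$. Let $\phi_\infty$ be arbitrary. By Proposition \ref{prop:cuspidal}, $\Phi=\Phi_{h,\phi}$ is cuspidal.

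By \eqref{eq:basic} and our supposition, $W_a\Phi(g\,m(y))=0$ for all $g\in G(\A^{S'})$ and $y\in Y$. For $p\notin S'$, let $T_p$ be the Hecke operator $K_pm(p)K_p$, and let $T_p(\tau)$ be its eigenvalue on the spherical vector of $\tau_p$. For $g\in G(\R)$, $y\in Y$, and every polynomial $R$ in finitely many variables, we obtain
\[
\sum_\tau R\big((T_p(\tau))_p\big)\,W_a\Phi_\tau(g\,m(y))=0 .
\]
The series $\sum_\tau W_a\Phi_\tau(g\,m(y))$ converges absolutely, since all derivatives of $\Phi$ are square-integrable. It thus defines a finite atomic measure on a product of compact intervals, with one atom for each packet. By the Stone--Weierstrass theorem this measure is zero. In other words, $m(y)\Phi$ satisfies the hypothesis of Lemma \ref{lem:null} for every $y\in Y$.

Let $b\in aY^2$ be rational with $ab>0$. If $\tau_\infty$ is $\psi^a$-generic, then $W_b\Phi_\tau(1)=0$ by Lemmas \ref{lem:null} and \ref{lem:spread}. If it is not, then $W_b$ vanishes on all of $\tau$. Hence $W_b\Phi(1)=0$. The functions $\phi_\infty$ are dense in the Schwartz space, so \eqref{eq:basic} now gives
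\begin{equation}\label{eq:vanishing}
c_h(t^2+b)\phi_f(t)=0\qquad\text{for all }t\in\Q\text{ and all }b\in\Q\cap aY^2\text{ with }ab>0 .
\end{equation}

A non-zero holomorphic cusp form has infinitely many non-zero coefficients. So $c_h(\xi)\neq0$ for arbitrarily large $\xi$, and every such $\xi$ lies in $d+p^j\Z_p$ for $p\in S$, and in $u+q\Z_q$. There are also arbitrarily large $t\in\Q$ with $\phi_f(t)\neq0$ and $t^2\in t_0^2+p^j\Z_p$ for $p\in S$. If $j$ was chosen large enough, then $b=\xi-t^2$ lies in $aY^2$ for all such pairs, and we can give it either sign. This contradicts \eqref{eq:vanishing}.
\end{proof}

\subsection{Integral values}

\begin{proposition}\label{prop:separation}
Let $a>0$, let $\tilde\pi$ be as in Theorem \ref{thm:W}, and let $\U=\U_S\times\prod_{p\notin S}\Z_p$ be compact and open. Suppose that $W_{t^2+a}$ vanishes on $\tilde\pi$ for all $t\in\Q\cap\U$. Let $\Sigma$ be a finite set of primes outside $S$ which split in $\Q(\sqrt{-a})$. If $h$ and $\phi$ are pure tensors, spherical outside $S\cup\Sigma$, and $\phi$ is supported on $\U_S\times\A^S$, then $(\Phi_{h,\phi})_\tau$ is $S$-null for every $\tau$ of weight one.
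\end{proposition}

\begin{proof}
Put $S'=S\cup\Sigma$ and $\Phi=\Phi_{h,\phi}$. Assume first that $\phi_p$ is supported on $\Z_p$ for all $p\in\Sigma$, so that $\phi_f$ is supported on $\U$. For a finite set $\mathcal P$ of primes outside $S'$, let $h^{\mathcal P}$ be obtained from $h$ by putting $h_p^-$ in place of $h_p^\circ$ for $p\in\mathcal P$. By \eqref{eq:basic}, $W_a\Phi_{h^{\mathcal P},\phi}$ vanishes on $G(\R)$. Representations of weight one have no Steinberg components, so Lemma \ref{lem:weightone} and Proposition \ref{prop:hecke} give
\begin{equation}\label{eq:separation}
\sum_{\tau\text{ of weight one}}\ \prod_{p\in\mathcal P}\lambda(\tau_p)\cdot W_a\Phi_\tau=0\qquad\text{on }G(\R).
\end{equation}
Only finitely many $\tau$ in this sum have $\Phi_\tau\neq0$, and they are unramified outside $S'$. Let $\mathcal C_0,\dots,\mathcal C_s$ be their packets, in any order, and let $\lambda_i(p)$ be the common value of $\lambda(\tau_p)$ on those in $\mathcal C_i$. Distinct packets differ at infinitely many primes. We can therefore choose distinct primes $p_1,\dots,p_s\notin S'$ with $\lambda_i(p_i)\neq\lambda_0(p_i)$. The product $\prod_{i=1}^s(\lambda(\tau_{p_i})-\lambda_i(p_i))$ vanishes on $\mathcal C_1,\dots,\mathcal C_s$ but not on $\mathcal C_0$. Expanding it and using \eqref{eq:separation}, we see that $\sum_{\tau\in\mathcal C_0}W_a(\Phi_1)_\tau$ vanishes on $G(\R)$. By Lemma \ref{lem:null}, applied to $\Phi_1$, the vector $\Phi_\tau$ is $S'$-null for every $\tau$ of weight one.

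Now fix such a $\tau$ and a prime $p\in\Sigma$, and write $\tau=\tau_p\otimes\tau^p$. Fix the components of $h$ and $\phi$ away from $p$, and a linear form $W'$ on $\tau^p$ which transforms by $\psi^a$ under $n(\Q_{S'\smallsetminus\{p\}})$. The map
\[
\alpha:\mathcal V_p\longrightarrow\tau_p,\qquad h_p\otimes\overline{\phi_p}\longmapsto(1\otimes W')(\Phi_{h,\phi})_\tau
\]
satisfies the hypothesis of Proposition \ref{prop:split}, so it is zero. Thus $(\Phi_{h,\phi})_\tau$ is $(S'\smallsetminus\{p\})$-null, with no condition on the support of $\phi_p$. Repeating this for the other primes of $\Sigma$ proves the statement.
\end{proof}

\begin{theorem}\label{thm:strong}
Let $a>0$, and let $t_0\in\Q$ be such that $d=t_0^2+a$ satisfies $\varepsilon(1/2,\pi\otimes\chi_d)=1$. Suppose that $(-a,e)_\ell=\sym e{\pi_\ell\otimes\chi_d}=-1$ for some prime $\ell$ and some $e\in\Q_\ell^\times$. Then every neighbourhood $\U$ of $t_0$ in $\A_f$ contains a good $t$.
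\end{theorem}

\begin{proof}
By \eqref{eq:sign}, the hypotheses persist when $t_0$ is moved slightly in $\A_f$. A compact subset of $\A_f$ contains only finitely many rational points which are not regular. So we may assume that $\U=\prod_{p\in S}\U_p\times\prod_{p\notin S}\Z_p$ is compact and open, and that all of its rational points are regular. We may also assume that $S$ contains $\ell$, as well as another prime at which the negative number $-ad$ is not a square. Let $\tilde\pi$ be attached to $(\pi,d)$.

We first construct $\delta$ satisfying \eqref{eq:delta}. Neither $\infty$ nor $\ell$ splits in $\Q(\sqrt{-a})$, so there is $c\in\Q^\times$ with $(-a,c)_v=-1$ exactly for $v\in\{\infty,\ell\}$. In particular $c<0$. The number $d$ is a norm from $\Q(\sqrt{-a})$. Multiplying $c$ by a suitable norm, we can therefore arrange by weak approximation that
\begin{equation}\label{eq:classes}
c\in de\,\Q_\ell^{\times2},\qquad c\in d\,\Q_p^{\times2}\quad\text{for }p\in S\smallsetminus\{\ell\}.
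\end{equation}
The sign $\sym{c/d}{\pi_v\otimes\chi_d}$ is then $-1$ exactly for $v\in\{\infty,\ell\}$, so $\varepsilon(1/2,\pi\otimes\chi_c)=1$ by \eqref{eq:sign}. If $t_1\in\Q$ is large at every $p\in S$, then $t_1^2+a$ is a square in $\Q_S$, and twisting by it preserves this root number. Theorem \ref{thm:weak}, applied to $\pi\otimes\chi_c$ and $t_1$, provides $t_2\in\Q$ such that $t_2^2+a$ is a square in $\Q_S$ and $L(1/2,\pi\otimes\chi_{c(t_2^2+a)})\neq0$.

Let $\delta$ be the square-free integer in the class of $c(t_2^2+a)$. It satisfies \eqref{eq:classes}, and $(-a,\delta)_v=(-a,c)_v$ for all $v$. By Theorem \ref{thm:W}, $\tilde\pi_v$ fails to be $\psi^\delta$-generic exactly for $v\in\{\infty,\ell\}$. Hence \eqref{eq:delta} holds.

If $p\notin S$ divides $\delta$, then $(-a,\delta)_p=1$ shows that $p$ splits in $\Q(\sqrt{-a})$. By our choice of $S$, the fields $\Q(\sqrt\delta)$ and $\Q(\sqrt{-a})$ are different. So there is a prime $q\notin S$ which is inert in the first and split in the second. With this $q$, all primes in the set $\Sigma$ of Proposition \ref{prop:period} split in $\Q(\sqrt{-a})$. Choose a box $Y$ with $Y\U_S=\U_S$, and let $h,\phi,\vartheta$ be given by that proposition.

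Suppose that $\U$ contains no good $t$. Then $W_{t^2+a}$ vanishes on $\tilde\pi$ for all $t\in\Q\cap\U$. For $y\in Y$, the translates of $h$ and $\phi$ by $\tilde m(y)$ still satisfy the hypotheses of Proposition \ref{prop:separation}. Thus $m(y)(\Phi_{h,\phi})_\tau$ is $S$-null for all $y\in Y$ and all $\tau$ of weight one. By Lemma \ref{lem:spread}, each of these projections $(\Phi_{h,\phi})_\tau$ is orthogonal to $\vartheta$. This contradicts $\langle\Phi_{h,\phi},\vartheta\rangle\neq0$.
\end{proof}

\subsection{Proofs of the results in the introduction}
We have $Q(x)=A(t^2+a)$ with $t=x+B/(2A)$ and $a=-\Delta/(4A^2)$. With $\pi=\pi_f\otimes\chi_A$, this gives $L(f,Q(x),k)=L(1/2,\pi\otimes\chi_{t^2+a})$, and the two notions of regularity agree.

\begin{proof}[Proof of Theorem \ref{thm:rational}]
If $AQ(t_0)>0$, Theorem \ref{thm:weak} gives a regular $x\in\Q$, close to $t_0$ at the given primes, with $L(f,Q(x),k)\neq0$. Let $m$ be its denominator, and apply Theorem \ref{thm:many} with $\U=B/(2A)+m^{-1}\hat\Z$. If $AQ(t_0)<0$, choose a rational $t_1\neq t_0$ with $Q(t_1)Q(t_0)>0$. The quadratic polynomial $x^2Q(t_1+1/x)$ has leading coefficient $Q(t_1)$, and for $x\neq0$ its values agree with values of $Q$ up to squares. After multiplying it by a square to clear denominators, we apply the previous case to it at the point $1/(t_0-t_1)$.
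\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
Under \eqref{H1}, apply Theorem \ref{thm:many} with $\U=B/(2A)+\hat\Z$. Under \eqref{H2}, Theorem \ref{thm:strong} produces an integer satisfying \eqref{H1}. Under \eqref{H3} we may assume after a translation that $C=0$, so that $B\neq0$. By Theorem \ref{thm:weak} there is an integer $d$ such that $Ad$ is a positive non-square and $L(f,d,k)\neq0$. Pell's equation $r^2-4Ads^2=1$ has a solution with $s\neq0$ and $r\equiv1\pmod{2A}$. The integer $n=B(r-1)/(2A)$ has $Q(n)=dB^2s^2$ and $Q'(n)=Br\neq0$, so it satisfies \eqref{H1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:elliptic}]
By modularity and \cite{Kol}, both groups are finite when the central value is non-zero. Part i) thus follows from Theorem \ref{thm:rational}.

For ii), note that $n^2+1$ takes both a non-zero residue and a non-residue value modulo any odd prime: take $n=0$, or $n^2\equiv r-1$ with $r$ the least non-residue. For even $n$ it takes the values $1$ and $5$ modulo $8$. So there is an even $n_0$ such that $d=n_0^2+1$ is prime to $N$, and such that $E^{(d)}$ has split multiplicative reduction at $\ell$ and non-split multiplicative reduction at every other prime dividing $N$. Its root number is
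\[
w(1)\chi_d(-N)=-\prod_{p\mid N}\big(-a_p(E)\chi_d(p)\big)=+1 .
\]
Since $\pi_{f,\ell}\otimes\chi_d$ is the Steinberg representation and $(-4,\ell)_\ell=-1$, hypothesis \eqref{H2} holds with $e=\ell$.
\end{proof}

\section{Local computations at unramified primes}\label{sec:unramified}

In this section we prove Propositions \ref{prop:cuspidal} and \ref{prop:hecke}. Fix $p\notin S$, and drop it from the notation. Thus $G=G(\Q_p)$ and $K=K_p$. Let
\[
K'=G\cap\begin{pmatrix}\Z_p&p^{-1}\Z_p\\p\Z_p&\Z_p\end{pmatrix},\qquad I=K\cap K',\qquad s'=\begin{pmatrix}0&p^{-1}\\-p&0\end{pmatrix}\in m(p^{-1})K .
\]
Then $K'$ is a maximal compact subgroup, generated by $s'$ and $n(p^{-1}\Z_p)$. The group $I$ is an Iwahori subgroup, and $G=PK'=PI\sqcup Ps'I$.

\subsection{Decomposition of the spherical vector}
For $b\in\Z_p^\times$, let $\omega_b$ be the Weil representation attached to $\psi^b$. The space of functions on $\Z_p/p\Z_p$ is stable under $\omega_b(\widetilde K')$. Indeed, $n(x/p)$ acts on it through multiplication by $\psi(bxt^2/p)$, and $\tilde s'$ acts by a multiple of the finite Fourier transform. Let $R_b$ be the subspace of even functions. It is irreducible, since $n(p^{-1}\Z_p)$ acts on it by distinct characters and the Fourier transform links each eigenline to that of $\mathbf 1_{p\Z_p}$. Fix a non-square $u\in\Z_p^\times$. These characters also show that $R_1\not\simeq R_u$.

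Restriction of functions to $\widetilde K'$ identifies all the representations $\tilde I(\nu)$, with $\nu$ unramified, as $\widetilde K'$-modules. Let $h_\nu$ be the $K$-fixed vector of $\tilde I(\nu)$ with $h_\nu(1)=1$. An $I$-fixed vector is determined by its values at $1$ and $\tilde s'$, and $h_\nu(\tilde s')=\kappa\,\nu(p)^{-1}$ with $\kappa\neq0$ independent of $\nu$.

Put $\nu_b=\chi_b|\cdot|^{-1/2}$. The map which sends $\phi$ to the function $g\mapsto\omega_b(g)\phi(0)$ embeds $R_b$ in $\tilde I(\nu_b)$, and takes $\mathbf 1_{\Z_p}$ to $h_{\nu_b}$. In this way we regard $R_1$ and $R_u$ as $\widetilde K'$-submodules of $\tilde\pi=\tilde I(\mu)$. They are orthogonal, being non-isomorphic. Since $\nu_1(p)=\sqrt p$ and $\nu_u(p)=-\sqrt p$, comparing values at $1$ and $\tilde s'$ gives
\begin{equation}\label{eq:decomposition}
h^\circ=h^++h^-,\qquad h^+=\tfrac12\Big(1+\frac{\sqrt p}{\mu(p)}\Big)h_{\nu_1}\in R_1,\qquad h^-=\tfrac12\Big(1-\frac{\sqrt p}{\mu(p)}\Big)h_{\nu_u}\in R_u .
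\end{equation}
The vector $h^-$ is fixed by $I$, and it is non-zero because $|\mu(p)|=1$.

\subsection{Proof of Proposition \ref{prop:cuspidal}}
The character $\psi^u$ of $n(p^{-1}\Z_p)$ does not occur in $R_1$. By \eqref{eq:decomposition}, $h^{[u]}$ is therefore a non-zero multiple of $\mathbf 1_{\pm1+p\Z_p}\in R_u$.

Let $R^{\rm odd}$ be the space of odd functions on $\Z_p/p\Z_p$, with the action of $\omega$. The subspace $R_u\otimes\overline{R^{\rm odd}}$ of $\mathcal V$ is stable under $K'$ and contains $h_p\otimes\overline{\phi_p}$. For $x\in\Z_p$, the element $n(x/p)$ acts on it through the characters $\psi((us^2-t^2)x/p)$ with $s\in\Z_p$ and $t\in\Z_p^\times$. None of these is trivial, so the average over $n(p^{-1}\Z_p)$ kills every $K'$-translate of $h_p\otimes\overline{\phi_p}$. As $G=PK'$ and $P$ normalizes $n(\Q_p)$, the constant term of $\Phi_{h,\phi}$ vanishes everywhere. \qed

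\subsection{Proof of Proposition \ref{prop:hecke}}
We take $h^-$ from \eqref{eq:decomposition}. The vector $v=h^-\otimes\overline{\phi^\circ}$ is fixed by $I$. It lies in $R_u\otimes\overline{R_1}$, which has no $K'$-fixed vector by Schur's lemma. Moreover $\langle h^-,h^\circ\rangle=\|h^-\|^2$. Hence
\begin{equation}\label{eq:averages}
e_{K'}v=0,\qquad e_Kv=c\,h^\circ\otimes\overline{\phi^\circ},\qquad\text{where }c=\|h^-\|^2/\|h^\circ\|^2>0 .
\end{equation}

The idempotents $e_K$ and $e_{K'}$ generate the Iwahori--Hecke algebra, and both kill the orthogonal complement of $\tau^K+\tau^{K'}$ in $\tau^I$. If this complement were non-zero, $\tau^I$ would be the sign character, and $\tau$ would be the Steinberg representation \cite{Borel}. So we can write $\alpha(v)=x+x'$ with $x\in\tau^K$ and $x'\in\tau^{K'}$. By \eqref{eq:averages}, $x'=-e_{K'}x$. If $\tau^K=0$, then both sides of the desired identity vanish, and we put $\lambda(\tau)=0$.

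Suppose that $\tau$ is unramified. Then $e_Ke_{K'}$ acts on the line $\tau^K$ by a scalar $\rho(\tau)\in[0,1]$. We have $\rho(\tau)\neq1$, because $K$ and $K'$ generate $G$ and $\tau$ is not trivial. Applying $e_K$ to $\alpha(v)=x-e_{K'}x$ gives
\[
(1-\rho(\tau))\,x=c\,\alpha(h^\circ\otimes\overline{\phi^\circ}).
\]
Also $W(x')=0$, since $x'$ is fixed by $n(p^{-1}\Z_p)$ and $a$ is a unit. The identity therefore holds with $\lambda(\tau)=c/(1-\rho(\tau))$.

Finally, $K'=I\sqcup Is'I$, so $e_Ke_{K'}e_K$ is a combination of the characteristic functions of $K$ and $Km(p)K$ with positive coefficients. It thus generates the spherical Hecke algebra, and $\rho(\tau)$ determines $\tau$. \qed

\section{Local computations at primes split in $\Q(\sqrt{-a})$}\label{sec:split}

It remains to prove Proposition \ref{prop:split}. We keep the notation of the previous section, and fix $r\in\Z_p^\times$ with $r^2=-a$. We use the filtration of $\mathcal V$ which underlies the symmetric square integral of Shimura and Gelbart--Jacquet \cite{GJ}, together with test vectors of Howe's type.

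\subsection{A Gelfand--Graev submodule}
To $v=h\otimes\bar\phi$ we attach the function $F_v(g,t)=h(\tilde g)\overline{\omega(\tilde g)\phi(t)}$. As $P\backslash G$ is compact, this identifies $\mathcal V$ with the space of smooth functions $G\to\mathcal S(\Q_p)$ satisfying
\begin{equation}\label{eq:induced}
F(n(x)m(y)g,t)=\psi(-xt^2)\mu(y)|y|^{3/2}F(g,yt).
\end{equation}
Evaluation at $t=0$ maps $\mathcal V$ onto the principal series of $G$ obtained by normalized induction from $\mu|\cdot|^{1/2}$, which is irreducible and not tempered. Let $\mathcal V_0$ be the kernel. As $\tau$ is tempered, it is enough to prove that $\alpha$ vanishes on $\mathcal V_0$.

By \eqref{eq:induced}, the map $v\mapsto F_v(\cdot,r)$ is an isomorphism from $\mathcal V_0$ onto the representation compactly induced from the character $\psi^a$ of $n(\Q_p)$. Since $\tau$ is unitary, Frobenius reciprocity gives a $\psi^a$-Whittaker functional $W$ on $\tau$, possibly zero, such that
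\begin{equation}\label{eq:frobenius}
\langle x,\alpha(v)\rangle=\int_{n(\Q_p)\backslash G}W(\tau(g)x)\,\overline{F_v(g,r)}\,dg\qquad\text{for all }x\in\tau,\ v\in\mathcal V_0 .
\end{equation}
We must show that $W=0$.

\subsection{Proof of Proposition \ref{prop:split}}
For $j\geq1$ consider the group
\[
J_j=K\cap\begin{pmatrix}1+p^j\Z_p&\Z_p\\p^{2j}\Z_p&1+p^j\Z_p\end{pmatrix}.
\]
The function $\phi_j=\mathbf 1_{r+p^j\Z_p}$ is supported on $\Z_p$ and fixed by $J_j$. For the lower triangular unipotent elements, this holds because its Fourier transform is supported on $p^{-j}\Z_p$. Let $h_j\in\tilde I(\mu)$ be the $J_j$-fixed vector supported on $\widetilde PJ_j$ with $h_j(1)=1$, and put $v_j=h_j\otimes\overline{\phi_j}$. By \eqref{eq:induced}, we have $v_j\in\mathcal V_0$, and $F_{v_j}(\cdot,r)$ is supported on $n(\Q_p)J_j$ and equals $1$ on $J_j$. Hence \eqref{eq:frobenius} gives
\[
\langle x,\alpha(v_j)\rangle=c_jW(x)\qquad\text{for all }x\in\tau^{J_j},
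\]
with a constant $c_j>0$.

Take $x=\alpha(v_j)$. The right-hand side vanishes by the hypothesis of the proposition, so $\alpha(v_j)=0$. The same identity then shows that $W$ vanishes on $\tau^{J_j}$ for every $j$. The union of these spaces consists of all vectors fixed by $n(\Z_p)$, and $W$ is invariant under $n(\Z_p)$. Therefore $W=0$, and $\alpha=0$. \qed

\end{document}
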